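\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eeps}{\tilde{O}(1)}

\title{A simple approximation scheme for capacitated VRP\\ in the Euclidean plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sitters showed that the capacitated vehicle routing problem (CVRP) on $n$ points in the Euclidean plane can be approximated within a factor $1+\eps$ in time $n^{f(\eps)\log\log n}$, for every capacity. We give a short, self-contained proof. The resulting algorithm is deterministic and even runs in time $n^{f(\eps)}$.

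We keep Sitters' plan of reducing CVRP to an $m$-paths problem, and replace its two difficult steps by elementary ones. Capacities are enforced by an exchange between two tours at a time, so no linear program is needed. Paths that cross a cut are gathered into bundles of equal size, so the dynamic program can store exact flows and its output needs no repair.
\end{abstract}

\section{Introduction}

The Capacitated Vehicle Routing Problem (CVRP) goes back to Dantzig and Ramser~\cite{DR59}. Vehicles based at one depot have to serve $n$ given points, no tour may serve more than $c$ of them, and the total length of the tours is to be minimized. This paper is about the Euclidean plane.

The first polynomial time approximation schemes (PTAS) required a restriction on the capacity. Haimovich and Rinnooy Kan~\cite{HR85} handled $c=O(\log\log n)$, Asano et al.~\cite{AKTT97} handled $c=O(\log n/\log\log n)$ and $c=\Omega(n)$, and Adamaszek et al.~\cite{ACL10} reached $c\le 2^{\log^{\delta}n}$ for some $\delta=\delta(\eps)>0$. For unrestricted $c$, Das and Mathieu~\cite{DM15} extended Arora's method for the TSP~\cite{Arora96,Arora98} to a quasi polynomial time scheme, which Jayaprakash and Salavatipour~\cite{JS23} made faster. On trees, Mathieu and Zhou~\cite{MZ23} obtained a PTAS for every $c$.

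Sitters~\cite{Sitters25} brought the running time in the plane down to $n^{f(\eps)\log\log n}$. In November 2026, Friggstad, Grandoni, Mousavi, Ren and Salavatipour~\cite{FGMRS26} announced a PTAS for Euclidean CVRP. We have not had access to their proof, so all comparisons below are with~\cite{Sitters25}. We claim no priority for the existence of a PTAS, nor for any step that may also occur in~\cite{FGMRS26}.

\paragraph*{Model and results}
The input is a capacity $c\ge1$, a depot $r\in\RR^2$, which we place at the origin, and $n\ge2$ \emph{input points} in $\RR^2$. We write $d(u,v)$ for the Euclidean distance and $d(v)=d(r,v)$. Points at the depot are served for free, so we assume $d(v)>0$. A tour may pass through a point without serving it. Its \emph{load} is the number of points it serves. The optimal cost is $\OPT$.

We assume that $1/\eps$ is an integer and at least $6$. Constants in $O(\cdot)$ are absolute and, as in~\cite{Sitters25}, constants in $\tilde O(\cdot)$ may depend on $\eps$. Logarithms are binary, and arithmetic on real numbers takes unit time.

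\begin{theorem}\label{thm:main}
CVRP in the Euclidean plane, with arbitrary capacity $c$, has a deterministic $(1+\eps)$-approximation algorithm with running time $n^{\eeps}$. In particular, it has an approximation scheme with running time $n^{\tilde O(\log\log n)}$.
\end{theorem}

The second sentence is the main theorem of~\cite{Sitters25}. We prove a ratio of $1+O(\eps)$, which suffices after rescaling $\eps$. Three classical facts are used without proof.
\begin{itemize}
\item A connected directed multigraph in which every indegree equals the outdegree has an Euler tour.
\item Two polygonal paths in a rectangle intersect if their endpoints alternate along its boundary.
\item Call a partition of $z$ cyclically ordered points \emph{non-crossing} if no two points of one class alternate with two points of another. There are $\frac1{z+1}\binom{2z}{z}\le4^z$ such partitions~\cite{Kreweras72}.
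\end{itemize}

\subsection{Outline of the algorithm and proof}

The plan is due to Sitters~\cite{Sitters25}. We first make all distances to the depot comparable. Tours then fall into $\eeps$ \emph{types}, where tours of one type run through the same sequence of \emph{anchor points}. We relax the capacity constraint and ask only that the \emph{average} load in each type be at most $c$. What remains is to cover the points by prescribed numbers of paths between anchor points. This \emph{general $m$-paths problem} is a question about connected flows, and it is solved by dynamic programming. Our proof departs from~\cite{Sitters25} in two main places.

The first is the return from average loads to individual loads. In~\cite{Sitters25} this takes a grouped bin packing LP, the rounding of an extreme point, a greedy completion, and a separate treatment of types with few tours. We take one overloaded and one underloaded tour of the same type, and exchange their initial parts up to the moment at which one of them has load exactly $c$. That tour is finished, and we repeat (Lemma~\ref{lem:balance}).

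The second is the size of the dynamic program. A cut has $P=\tilde O(\log n)$ portals, so storing the flow through each portal seems to require $n^{\Theta(P)}$ states. Sitters rounds the flows, which destroys flow conservation, and then restores it level by level with the help of a special portal layout. We reroute the optimal solution instead. If $x$ paths cross a cut, we gather them into bundles of $\lceil x/P\rceil$ neighbours and send each bundle through a single portal (Lemma~\ref{lem:bundle}). This costs about as much as moving to portals does anyway. There are at most $4^P=n^{\eeps}$ ways to put $P$ identical bundles on $P$ portals, so the flows can be stored exactly.

Bundling is a geometric form of the linear grouping of Fernandez de la Vega and Lueker~\cite{FL81}. Similar grouping has been applied to the loads of partial tours in~\cite{JS23,MZ23}. The dissection by sparsely crossed cuts, the portals, and the use of Catalan numbers come from the first version of Arora's scheme~\cite{Arora96}.

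\section{A reduction from CVRP to the $m$-paths problem}\label{sec:reduction}

Algorithm~\ref{alg:main} shows the reduction. Its steps are explained in the next three subsections.

\begin{algorithm}[h]
\caption{From CVRP to the general $m$-paths problem}\label{alg:main}
\begin{algorithmic}
\For{each partition listed in Lemma~\ref{lem:bounded}, and each of its parts}
  \For{each guess of the numbers $m_t$ and $n_{t,i}$ (Section~\ref{sec:types})}
    \State Solve the general $m$-paths instance. Skip the guess if it is infeasible.
    \State Join the paths into tours and balance their loads (Lemma~\ref{lem:balance}).
  \EndFor
  \State Keep the cheapest solution for this part.
\EndFor
\State \Return the kept solutions for the partition with the smallest total cost.
\end{algorithmic}
\end{algorithm}

\subsection{Bounded instances}

Let $D=2^{1/\eps}$. A set of input points is \emph{bounded} if $d(v)\le D\cdot d(u)$ for all of its points $u,v$. The following argument is from~\cite{Sitters25}, and an earlier reduction of this kind is in~\cite{ACL10}.

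\begin{lemma}\label{lem:bounded}
In polynomial time we can list at most $n+1$ partitions of the input points into bounded sets such that, for one of them, the optimal costs of the parts sum to at most $(1+3\eps)\OPT$.
\end{lemma}
\begin{proof}
For $\theta\in[0,1)$, group the points by the value of $\lfloor\theta+\eps\log d(v)\rfloor$. Each group is bounded. As $\theta$ grows, each value changes at most once, so at most $n+1$ partitions arise.

Choose $\theta$ uniformly at random. Let $uv$ be an edge between input points in an optimal solution, with $d(u)\le d(v)$. If $u$ and $v$ lie in different groups, replace this edge by a trip via the depot. This adds $d(u)+d(v)-d(u,v)\le2d(u)$, and it happens with probability at most
\[
\eps\log\frac{d(v)}{d(u)}\le\frac{\eps}{\ln2}\cdot\frac{d(u,v)}{d(u)}.
\]
The expected increase for the edge is thus at most $3\eps\,d(u,v)$. After all replacements, every tour serves only one group.
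\end{proof}

\subsection{The subproblems of a bounded instance}\label{sec:types}

Fix a bounded set $V$ and scale it so that $1\le d(v)\le D$ for all $v\in V$. From now on, $\OPT$ is the optimal cost for $V$. Note that $\OPT\ge2$. Let
\[
L=D/\eps+2D\qquad\text{and}\qquad k=L/\eps .
\]
The \emph{anchor points} are the points of the lattice $(\eps/k)\ZZ^2$ in the square $[-D,D]^2$. Every point of this square is within distance $\eps/k$ of an anchor point. A \emph{path} from $a$ to $b$ goes by straight edges from $a$, through the zero or more input points that it serves, to $b$.

\begin{definition}
A \emph{type} is a sequence $t=(t_0,\dots,t_k)$ of anchor points with $t_0=t_k=r$. A \emph{tour of type $t$} consists of $k$ \emph{legs}. Leg $i$ is a path from $t_{i-1}$ to $t_i$ that serves only points within distance $2\eps$ of $t_i$.
\end{definition}

The number of types depends on $\eps$ only.

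\begin{lemma}\label{lem:types}
There is a feasible solution of cost at most $(1+4\eps)\OPT$ that consists of at most $\min\{n,\OPT\}$ tours, each of which has a type.
\end{lemma}
\begin{proof}
Follow each optimal tour, and insert a trip to the depot and back whenever a further distance $D/\eps$ of the original tour has been covered. Each trip costs at most $2D$, so the total length becomes at most $(1+2\eps)\OPT\le2\OPT$. The resulting tours have length at most $L$ and lie in $[-D,D]^2$. Discard those that serve no point. The others have length at least $2$, so there are at most $\min\{n,\OPT\}$ of them.

Divide each tour into $k$ pieces of equal length, which is at most $\eps$. At the end of piece $i$, make a detour to the nearest anchor point $t_i$ and back. This costs at most $2\eps$ per tour, and hence at most $2\eps\OPT$ in total. The points served on piece $i$ are within distance $\eps+\eps/k\le2\eps$ of $t_i$. Shortcutting now gives the legs.
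\end{proof}

For each type $t$ we guess the number $m_t$ of tours of that type, and for each $i$ the total number $n_{t,i}$ of points served on their $i$-th legs. That is, we try all $n^{\eeps}$ choices of numbers in $\{0,\dots,n\}$ that satisfy
\begin{equation}\label{eq:average}
\sum_{i=1}^k n_{t,i}\le c\,m_t\qquad\text{for every type }t.
\end{equation}
Each guess leads to an instance of the following variant of Sitters' subproblem.

\medskip\noindent\textbf{General $m$-paths problem.}
We are given a set $V\subseteq[-D,D]^2$ of at most $n$ input points and $\eeps$ \emph{colours}. Each colour $j$ comes with
\begin{itemize}
\item two points $a_j,b_j\in[-D,D]^2$, possibly equal,
\item a number of paths $m_j\in\{1,\dots,n\}$ and a number of points $n_j\ge0$,
\item a set $V_j\subseteq V$ of allowed points.
\end{itemize}
A solution has, for each $j$, exactly $m_j$ paths from $a_j$ to $b_j$ that together serve $n_j$ points, all from $V_j$. Each input point must be served exactly once. The cost is the total length.

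\medskip
A guess gives one colour $j=(t,i)$ for each type $t$ with $m_t\ge1$ and each $i\in\{1,\dots,k\}$. We set $a_j=t_{i-1}$, $b_j=t_i$, $m_j=m_t$ and $n_j=n_{t,i}$, and we let $V_j$ consist of the input points within distance $2\eps$ of $t_i$.

\subsection{From paths to feasible tours}

Given a solution to this instance, we form $m_t$ tours of type $t$ by giving each of them one path of every colour $(t,i)$, in an arbitrary way. By~\eqref{eq:average}, their total load is at most $c\,m_t$. The next lemma makes each single tour feasible.

\begin{lemma}\label{lem:balance}
Given $m$ tours of type $t$ with total load at most $cm$, we can find in polynomial time $m$ tours that serve the same points, have load at most $c$ each, and are in total at most $4\eps m$ longer.
\end{lemma}
\begin{proof}
Suppose that some tour $A$ has load more than $c$. Then some tour $B$ has load less than $c$. Let $h_i$ be the number of points served by legs $1,\dots,i$ of $A$ and legs $i+1,\dots,k$ of $B$ together. Since $h_0<c<h_k$, there is an $i$ with $h_{i-1}<c\le h_i$. Exchange the first $i-1$ legs of $A$ and $B$, which costs nothing. Now $B$ has load $h_{i-1}$, so it has room for exactly $s=c-h_{i-1}\ge1$ more points. Leg $i$ of $A$ serves at least $h_i-h_{i-1}\ge s$ points.

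Let $v$ be the first of the last $s$ points on that leg, and insert a visit to $t_i$ just before $v$. This costs at most $2d(v,t_i)\le4\eps$. The leg now ends with a loop from $t_i$ to $t_i$ that serves $s$ points. Move this loop to the end of leg $i$ of $B$, and shortcut the extra visit to $t_i$.

Both tours still have type $t$, and $B$ has load exactly $c$. Set $B$ aside. The other $m-1$ tours have total load at most $c(m-1)$, so the lemma follows by induction.
\end{proof}

\begin{theorem}\label{thm:reduction}
Suppose that in time $n^{\eeps}$ we can decide whether an instance of the general $m$-paths problem is feasible and, if so, find a solution of cost at most $(1+O(\eps))Z+O(\eps)$, where $Z$ is its optimal cost. Then Algorithm~\ref{alg:main} is a $(1+O(\eps))$-approximation algorithm for CVRP with running time $n^{\eeps}$.
\end{theorem}
\begin{proof}
Consider a bounded set. There are $n^{\eeps}$ guesses, and by Lemma~\ref{lem:balance} each guess that is not skipped gives a feasible CVRP solution. For the guess that describes the solution of Lemma~\ref{lem:types}, we have $Z\le(1+4\eps)\OPT$ and $\sum_tm_t\le\OPT$. Since $\OPT\ge2$, the cost obtained for this guess is at most
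\[
(1+O(\eps))Z+O(\eps)+4\eps\sum_tm_t\le(1+O(\eps))\OPT .
\]
Now sum over the parts of the good partition of Lemma~\ref{lem:bounded}.
\end{proof}

\section{An $n^{\eeps}$ time approximation scheme}\label{sec:paths}

It remains to give the algorithm for the general $m$-paths problem that Theorem~\ref{thm:reduction} asks for.

\subsection{Grid, cuts, and portals}

\paragraph*{Rounding}
Call the input points and the points $a_j,b_j$ \emph{terminals}. Every solution has $M=|V|+\sum_jm_j=\tilde O(n)$ edges. Scale the plane by $M/\eps$ and move each terminal to a nearest point whose two coordinates are \emph{even} integers. The sets $V_j$ stay as they are, and several terminals may now share a location. The cost of any solution changes by at most $2\sqrt2M$, which is less than $3\eps$ in the old scale. So it suffices to find a $(1+O(\eps))$-approximation for the rounded instance. From now on, $Z$ is the optimal cost of that instance.

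\paragraph*{Rectangles and cuts}
All \emph{rectangles} below are closed and axis-parallel, and their corners have two \emph{odd} coordinates. Hence no terminal lies on the boundary $\partial R$ of a rectangle $R$. Fix such a square $R_0$ that contains all terminals and has side length $N=\tilde O(n)$. We only consider the $O(N^4)$ rectangles inside $R_0$. The \emph{size} of a rectangle is the length of its longer side, and the rectangle is \emph{small} if its size is at most $1/\eps$.

A \emph{cut} of $R$ is a segment that splits $R$ into two rectangles. A \emph{dissection} is a binary tree of rectangles with root $R_0$, in which the small rectangles are the leaves and every other rectangle is split into its two children by a cut.

\paragraph*{Portals and patterns}
A \emph{gate} is an integer point with one odd and one even coordinate. A cut of length $h$ contains $h/2$ gates, spaced $2$ apart, and its endpoints are not gates. Let
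\[
P=\lceil(\log N)/\eps\rceil,\qquad\text{so that}\qquad 4^P=n^{\eeps}.
\]
The \emph{portals} of the cut are its first gate and every $\lceil h/(2P)\rceil$-th gate after that. There are at most $P$ of them, and each point of the cut is within distance $h/P+2$ of one.

\begin{definition}
A \emph{pattern} on a cut is a multiset of $x\le M$ of its portals in which all multiplicities, with at most one exception, are multiples of $\lceil x/P\rceil$. A multiset of points is \emph{simple} if it is empty or is the restriction of a pattern on some cut to a subsegment of that cut.
\end{definition}

A nonempty pattern on a given cut is determined by $x$, the exceptional portal, and the integer quotients of the multiplicities by $\lceil x/P\rceil$. These quotients are at most $P$ nonnegative integers with sum at most $P$, which leaves at most $\binom{2P}{P}\le4^P$ choices. There are $O(N^3)$ cuts, and a pattern has $O(P^2)$ restrictions. Therefore
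\begin{equation}\label{eq:simple}
\text{the number of simple multisets is }O(N^3MP^34^P)=n^{\eeps},
\end{equation}
and we can list them in advance.

\begin{lemma}\label{lem:bundle}
Suppose that $x\le M$ segments cross a cut of length $h$, each in a single point. We can replace each segment $uv$ by two segments $up$ and $pv$, where $p$ is a portal, so that the chosen portals form a pattern and the total length grows by at most $4x(h/P+1)$.
\end{lemma}
\begin{proof}
Assume $x\ge1$ and let $g=\lceil x/P\rceil$. Sort the crossings along the cut and divide them into \emph{bundles} of $g$ consecutive crossings, where the last bundle may be smaller. Send each bundle through a portal nearest to its first crossing. The chosen portals form a pattern.

Moving all crossings of a bundle to its first crossing takes a total distance of at most $g-1$ times the length of the interval that the bundle spans. These lengths sum to at most $h$, so over all bundles the distance is at most $(g-1)h\le xh/P$. Moving on to the portals takes at most $x(h/P+2)$. By the triangle inequality, the length grows by at most twice the total distance moved.
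\end{proof}

\subsection{Networks}

The dynamic program does not keep track of individual paths. It builds one connected flow for each colour.

An \emph{arc} in a rectangle $R$ is a directed segment between two distinct integer points of $R$, from its \emph{tail} to its \emph{head}, that meets $\partial R$ at most in its endpoints. A \emph{network} in $R$ is a multiset of coloured arcs in $R$, together with a colouring of the input points in $R$ in which only points of $V_j$ get colour $j$. Its cost is the total length of the arcs. The \emph{drawing} $U_j\subseteq R$ is the union of the arcs of colour $j$, the input points of colour $j$, and the point $a_j$ if it lies in $R$. We regard $U_j$ as a subset of the plane, so two of its arcs that cross belong to the same component.

\begin{definition}\label{def:valid}
A network in $R$ is \emph{valid} if the following holds for every colour $j$.
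\begin{enumerate}
\item[(a)] At each point in the interior of $R$, the outdegree minus the indegree in colour $j$ is $m_j$ at $a_j$, $-m_j$ at $b_j$, and $0$ elsewhere. (If $a_j=b_j$, it is $0$ at every interior point.)
\item[(b)] Each component of $U_j$ contains $a_j$ or meets $\partial R$.
\item[(c)] On each side of $R$, the heads of the arcs of colour $j$ form a simple multiset, and so do the tails.
\end{enumerate}
A valid network in $R_0$ is \emph{complete} if no arc meets $\partial R_0$ and, for every $j$, exactly $n_j$ input points have colour $j$.
\end{definition}

\begin{lemma}\label{lem:euler}
A complete network can be turned in polynomial time into a solution of no larger cost.
\end{lemma}
\begin{proof}
Fix a colour $j$. By (b), the drawing $U_j$ is connected. Subdivide every two intersecting arcs of colour $j$ at a common point, and subdivide each arc at the terminals on it. Add $m_j$ auxiliary arcs from $b_j$ to $a_j$. We obtain a connected directed multigraph whose vertices include the locations of all input points of colour $j$. By (a), it has an Euler tour. Deleting the auxiliary arcs from this tour leaves $m_j$ walks from $a_j$ to $b_j$. Let each point of colour $j$ be served by one walk that visits it, and shortcut the walks to paths.
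\end{proof}

\begin{lemma}\label{lem:structure}
Every feasible instance has a dissection and a complete network $F$ of cost at most $(1+O(\eps))Z$ with the following properties. Each arc of $F$ lies in a leaf, each leaf contains at most $M$ arcs, and the part $F[R]$ of $F$ inside $R$ is a valid network for every rectangle $R$ of the dissection.
\end{lemma}
\begin{proof}
Start with the coloured, directed edges of an optimal solution, omitting those of length zero. We split rectangles from the top down and reroute arcs as we go. Each arc belongs to one current rectangle, and each current rectangle $R$ satisfies the following invariant.
\begin{quote}
$R$ has at most $M$ arcs, they satisfy (c), and each of their endpoints is a terminal or a gate on $\partial R$.
\end{quote}
This holds for $R_0$.

\emph{Choosing a cut.} Let $R$ have size $W>1/\eps\ge6$, say with a horizontal longer side, and let $\ell$ be the total length of its arcs. By the invariant and the parities of the coordinates, no endpoint of an arc lies on a cut of $R$. At least $\lfloor W/6\rfloor\ge W/12$ vertical cuts lie in the middle third of $R$. An arc of length $\lambda$ crosses at most $\lambda/2$ of them, since at most $\lambda/2$ odd integers lie strictly between the first coordinates of its endpoints. So one of these cuts is crossed by at most $6\ell/W$ arcs. Split $R$ along this cut.

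\emph{Rerouting.} Apply Lemma~\ref{lem:bundle} to the crossing arcs, separately for each colour and each of the two directions of crossing. The cut has length at most $W$, so the total length grows by at most
\begin{equation}\label{eq:step}
4\cdot\frac{6\ell}{W}\Big(\frac WP+1\Big)=24\Big(\frac1P+\frac1W\Big)\ell .
\end{equation}
The portals lie in the interior of $R$, so every new segment is an arc in one of the two children. Each old arc gives at most one arc in each child. On the cut, the heads and the tails of each colour in either child form patterns. On its other three sides they form restrictions of simple multisets, and these are simple. Thus both children satisfy the invariant.

\emph{Cost.} Stop when all current rectangles are small, and let $F$ be the resulting network. Along a path from the root to a leaf, the size never grows, and any two consecutive splits multiply it by at most $2/3$. So the path has $O(\log N)$ splits, and their sizes $W>1/\eps$ satisfy $\sum1/W\le2\eps\sum_{i\ge0}(2/3)^i=6\eps$. By~\eqref{eq:step} and induction over the tree, the cost of $F$ is at most $Z$ times the maximum, over these paths, of
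\[
\prod\Big(1+\frac{24}P+\frac{24}W\Big)\le\exp\Big(\frac{O(\log N)}P+144\eps\Big)=1+O(\eps).
\]

\emph{Validity.} Let $R$ be a rectangle of the dissection. Rerouting inside $R$ does not change the heads and tails on $\partial R$, so $F[R]$ satisfies (c). The arcs of colour $j$ in $F$ still form $m_j$ walks from $a_j$ to $b_j$ that visit the $n_j$ points of colour $j$ and avoid $\partial R_0$. Every arc of $F$ that meets the interior of $R$ belongs to $F[R]$, which gives (a). Following a walk backwards from any of its points in $R$, we reach $a_j$ or $\partial R$, which gives (b). In particular, $F=F[R_0]$ is complete.
\end{proof}

\subsection{Configurations and the dynamic program}

For a valid network in $R$, the \emph{ports} of colour $j$ are the endpoints on $\partial R$ of the arcs of colour $j$, together with $a_j$ if it lies in $R$. Condition (b) says that every component of $U_j$ contains a port.

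\begin{definition}
The \emph{configuration} of a valid network in $R$ records, for each colour $j$,
\begin{itemize}
\item the multiset of heads and the multiset of tails on each side of $R$,
\item the partition of the ports according to the components of $U_j$,
\item the number of input points of colour $j$.
\end{itemize}
\end{definition}

All complete networks have the same configuration, and every valid network in $R_0$ with that configuration is complete.

\begin{lemma}\label{lem:count}
The valid networks in a rectangle $R$ have only $n^{\eeps}$ different configurations.
\end{lemma}
\begin{proof}
There are $\eeps$ colours, so it suffices to consider one colour $j$. By~\eqref{eq:simple}, there are $n^{\eeps}$ choices for the eight multisets. They contain at most $8P$ distinct points. Different components of $U_j$ are disjoint, so they cannot contain two paths whose endpoints alternate along $\partial R$. The partition of these points is therefore non-crossing, which leaves at most $4^{8P}=n^{\eeps}$ choices. Finally, there are at most $8P+1$ choices for the class of $a_j$ and $n+1$ choices for the number of input points.
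\end{proof}

\begin{algorithm}[h]
\caption{The dynamic program}\label{alg:dp}
\begin{algorithmic}
\For{each rectangle $R$, in order of increasing area}
  \If{$R$ is small}
    \State The candidates are the networks in $R$ with at most $M$ arcs.
  \Else
    \State The candidates are the unions $F_1\cup F_2$, where a cut splits $R$ into $R_1$ and $R_2$,
    \State and $F_1$ and $F_2$ are stored for $R_1$ and $R_2$.
  \EndIf
  \State For each configuration, store one cheapest valid candidate, if there is any.
\EndFor
\State \Return the complete network stored for $R_0$, or ``infeasible'' if there is none.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:dp}
On a feasible instance, Algorithm~\ref{alg:dp} returns a complete network of cost at most $(1+O(\eps))Z$.
\end{lemma}
\begin{proof}
Let a cut split $R$ into $R_1$ and $R_2$, and let $F_1$ and $F_2$ be valid networks in these rectangles. We claim that their configurations determine whether $F_1\cup F_2$ is valid and, if it is, its configuration.

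Condition (a) can fail only on the cut, where all degrees are recorded. The heads and tails on $\partial R$ are recorded as well, which settles (c). The numbers of input points add up. The two drawings of colour $j$ meet only in ports on the cut, and each of their components contains a port. So the components of their union are found by merging the classes of the two partitions that share a port. This settles (b), gives the new partition, and proves the claim.

Now take $F$ and the dissection from Lemma~\ref{lem:structure}. We show by induction that, for each rectangle $R$ of the dissection, some stored network has the configuration of $F[R]$ and no larger cost. If $R$ is a leaf, then $F[R]$ is itself a valid candidate. Otherwise, take the networks that the induction provides for the two children of $R$. By the claim, their union is a valid candidate with the configuration of $F[R]$, and it costs no more than $F[R]$. The case $R=R_0$ proves the lemma.
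\end{proof}

\paragraph*{Running time}
A small rectangle contains $\eeps$ integer points, so it has $\eeps$ possible coloured arcs and $(M+1)^{\eeps}$ choices for their multiplicities. Input points with the same location and the same allowed colours are interchangeable. They form $\eeps$ classes, and it suffices to choose how many points of each class get each colour. So only $n^{\eeps}$ candidates need to be listed.

Any other rectangle has $O(N)$ cuts and hence, by Lemma~\ref{lem:count}, $n^{\eeps}$ candidates. A candidate is a union of at most $N^2$ networks in small rectangles, so it has at most $N^2M$ arcs. Its validity and configuration can thus be computed in time $n^{\eeps}$. As there are $O(N^4)$ rectangles, Algorithm~\ref{alg:dp} runs in time $n^{\eeps}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:euler} and~\ref{lem:dp}, Algorithm~\ref{alg:dp} returns a network exactly when the instance is feasible, and this network yields a $(1+O(\eps))$-approximate solution of the rounded instance. Undoing the rounding gives an additive error of $O(\eps)$ in the old scale. So the hypothesis of Theorem~\ref{thm:reduction} holds. All steps are deterministic.
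\end{proof}

\section{Generalizations}

Lemmas~\ref{lem:bounded} and~\ref{lem:balance} use only the triangle inequality. With a finer lattice of anchor points, all of Section~\ref{sec:reduction} carries over to Euclidean space of any fixed dimension.

Section~\ref{sec:paths} uses the plane in two ways. First, the partitions in Lemma~\ref{lem:count} are non-crossing. This is needed only for the polynomial running time: the trivial bound $(8P)^{8P}=n^{\tilde O(\log\log n)}$ on the number of all partitions already gives the theorem of~\cite{Sitters25}. Second, cuts are one-dimensional, so $\tilde O(\log n)$ portals and bundles suffice. In three dimensions the same precision takes about $P^2$ portals per cut, and the count in~\eqref{eq:simple} is no longer polynomial.

\end{document}
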